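\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\UH}{\mathcal{UH}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A short proof of the robust ten martini theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Ge, Jitomirskaya and You that analytic
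one-frequency Schr\"odinger operators of Type I have Cantor spectrum at every
irrational frequency. By a first variation of the Lyapunov exponent, a spectral
interval forces a linear relation between four Green's functions. Averaging a
$2\times2$ minor along the orbit shows that this relation is impossible. No
reducibility, small denominators or dual cocycles are involved. The same
argument excludes spectral intervals of positive Lyapunov exponent for every
analytic potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hofstadter's picture \cite{hof} suggests that the spectrum of
\begin{equation}\label{sch}
(H_xu)_j=u_{j+1}+u_{j-1}+v(x+j\alpha)u_j,\qquad u\in\ell^2(\Z),
\end{equation}
is a Cantor set when $v=2\lambda\cos2\pi x$, $\lambda\ne0$, and $\alpha$ is
irrational. This is the ten martini problem. Avila and Jitomirskaya \cite{aj}
settled it after Choi--Elliott--Yui \cite{cey} and Puig \cite{puig} had treated
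Liouville and Diophantine frequencies by unrelated methods. These proofs depend
on $v$ being the cosine. The robust problem asks for the same conclusion on an
open set of analytic potentials. Some hypothesis is needed, since Argentieri and
Avila have announced analytic examples whose spectra contain intervals (see
\cite{gjy2}). Ge, Jitomirskaya and You found a suitable hypothesis and solved
the problem, first for even trigonometric polynomials \cite{gjy0} and then in
general \cite{gjy}. Our purpose is to prove their theorem in a few pages.

Throughout, $\alpha\in\R\setminus\Q$, $\T=\R/\Z$, and $v\in C^\omega(\T,\R)$. Let
$|\Im x|<h$ be the largest strip on which $v$ is holomorphic, and let $\Sigma$ be
the spectrum of $H_x$ for real $x$. For $z\in\C$ and $|y|<h$ put
\[
L_y(z)=\lim_{n\to\infty}\frac1n\int_\T
\ln\|S_z(x+iy+(n-1)\alpha)\cdots S_z(x+iy)\|\,dx,
\quad
S_z=\begin{pmatrix}z-v&-1\\1&0\end{pmatrix},
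\]
and $L=L_0$. For real $E$, the function $y\mapsto L_y(E)$ is even, convex and
piecewise affine, with slopes in $2\pi\Z$ \cite{avila}. Its right derivative at
$0$ is $2\pi\omega(E)$, where $\omega(E)$ is the \emph{acceleration}.

\begin{Definition}[\cite{gjy0,gjy}]
The \emph{T-acceleration} $\bar\omega(E)$ is the first nonzero slope of
$y\mapsto L_y(E)/2\pi$ on $(0,h)$, or $0$ if there is none. The energy $E$ is of
\emph{Type I} if $\bar\omega(E)=1$. The operator is of \emph{Type I} if every
$E\in\Sigma$ is.
\end{Definition}

\begin{Theorem}[\cite{gjy}]\label{main1}
For every irrational $\alpha$, the spectrum of a Type I operator \eqref{sch} is a
Cantor set.
\end{Theorem}

As in \cite{gjy}, this is a special case of a statement local in the energy. Let
$\Sigma^1=\{E\in\Sigma:\bar\omega(E)=1\}$.

\begin{Theorem}[\cite{gjy}]\label{main2}
For every irrational $\alpha$ and real analytic $v$, the set
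$\overline{\Sigma^1}$ is empty or a Cantor set.
\end{Theorem}

Half of our proof makes no use of the Type I condition. It therefore also
recovers the absence of supercritical intervals, which is the subject of the
later paper \cite{gjy2}.

\begin{Theorem}[\cite{gjy2}]\label{main3}
For every irrational $\alpha$ and real analytic $v$, the Lyapunov exponent $L$
vanishes on the interior of $\Sigma$.
\end{Theorem}

The proof in \cite{gjy} approximates $v$ by trigonometric polynomials. It uses
the multiplicative Jensen formula \cite{gjyz} to split the dual cocycles, and
passes to the limit in their symplectic centers, following \cite{gj}. It then
develops Kotani theory on the limit, reduces to rotations, and rules out the
reduction by a quantitative form of Puig's argument that depends on the
continued fraction of $\alpha$. The proof in \cite{gjy2} extends this scheme to
centers of any dimension. The stronger ``dry'' statements for noncritical Type I
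energies \cite{lxz,ge} rest on the dual center and on almost reducibility. For
$L>0$ and Diophantine $\alpha$ there is also a multiscale proof without duality,
by Han, Schlag and Yang \cite{hsy}, which builds on Goldstein--Schlag \cite{gs}.

We use none of these results. Our inputs are the standard facts recalled in
Section~\ref{pre}, the most recent of which is Avila's description of
$y\mapsto L_y$.

\begin{Remark}
\begin{enumerate}
\item The plan of combining Kotani theory \cite{kot,sim} with a Wronskian
obstruction \cite{puig} comes from \cite{aj,gjy0,gjy}. To our knowledge, the way
both steps are carried out here (Propositions \ref{puig} and \ref{kotani}) is
new.
\item That acceleration counts dual solutions was discovered in \cite{gjyz}.
Differences of dual resolvents at different complex phases are used to build the
center in \cite{gj} and \cite[Section 9]{gjy}. For small potentials, a
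construction in weighted spaces without truncation is given in \cite{lwyz}.
Lemma~\ref{rank} is the only fact of this kind that we need, and we prove it by
the usual trace formula for an index.
\item Passing to an energy of minimal acceleration is a device from
\cite{gjy2,hsy}. Integrating the Lyapunov exponent in a parameter to make it
differentiable is an idea of Avila \cite{avila2}. For the cosine, the
coefficients of the resolvent in the rotation algebra were studied by Riedel
\cite{riedel}.
\item The argument produces gaps but not their labels, so it does not give the
dry statements.
\end{enumerate}
\end{Remark}

\subsection{Structure of the rest of the paper}
Section~\ref{strategy} outlines the proof and Section~\ref{pre} contains the
preliminaries. Section~\ref{typeI} turns the Type I condition into a rank one
property. Sections \ref{spuig} and \ref{skotani} contain the two main steps. They
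are combined in Section~\ref{super} to prove Theorem~\ref{main3}, and in
Section~\ref{sub} to prove Theorems \ref{main1} and \ref{main2}.

\section{The strategy}\label{strategy}

Suppose that an interval $I$ lies in $\Sigma$. We compare four inverses of $H-E$.
Two of them are the boundary values $R(E\pm i0)$ of the resolvent. The other two,
$X^\pm(E)$, are holomorphic across $I$. If $L>0$, they are the Green's functions
at the complex phases $x\pm i\e$. If $L=0$, they are the upper and lower
triangular inverses, which are the Green's functions of the Aubry dual at complex
phases.

\textbf{Kotani theory.} In both cases $L$ coincides on $I$ with a lower bound that
depends smoothly on the potential and remains a lower bound when the potential is
perturbed. So the two have the same first variation. This gives, in the sense of
distributions,
\[
R(E+i0)+R(E-i0)=X^+(E)+X^-(E).
\]

\textbf{Puig's argument.} Each of the four inverses is a rank one perturbation of
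one and the same holomorphic matrix. If $L>0$, this is the usual formula for the
Green's function of a second order equation. If $L=0$, it holds on the dual side,
because of the Type I condition. Hence the minor $G(0,0)G(n,n)-G(0,n)G(n,0)$ is an
affine function of the inverse $G$, and it obeys the same four term relation.
Averaged over $n$ and the phase, the minor becomes the square of the averaged
diagonal entry. Thus the averaged diagonal entries of $R(E\pm i0)$ and those of
$X^\pm(E)$ are two pairs of numbers with equal sums and equal sums of squares. The
pairs must then coincide, and this is easily seen to be false.

For $L>0$ one may think of the second step as an averaged form of the mechanism
in \cite{gs,hsy}: eigenvalue curves of opposite slopes cannot cross.

\section{Preliminaries}\label{pre}

We write $\T_y=\{x\in\C/\Z:\Im x=y\}$ and $v=\sum_m\hat v_me^{2\pi imx}$. The
letter $D$ denotes an open disc centered on $\R$, with $I=D\cap\R$ and
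$D^\pm=D\cap\{\pm\Im z>0\}$.

\subsection{Cocycles and global theory}
Let $\UH$ be the set of $(z,y)$ for which the cocycle $(\alpha,S_z)$ is uniformly
hyperbolic over $\T_y$. Uniform hyperbolicity is an open condition on $z$, $y$ and
the potential, and the invariant directions depend smoothly on the cocycle. We use
the following published facts. For the first two see also \cite{df}.

\begin{enumerate}
\item[(F1)] $\Sigma$ has no isolated points, and the Thouless formula
$L(z)=\int\ln|z-E'|\,dN(E')$ holds on $\C$, where $dN$ is the density of states
measure \cite{as,cs}. In particular $L(E+i\eta)\downarrow L(E)\ge 0$ as
$\eta\downarrow0$.
\item[(F2)] $(z,0)\in\UH$ if and only if $z\notin\Sigma$ \cite{johnson}.
\item[(F3)] For $z\in\C$, the function $y\mapsto L_y(z)$ is convex and piecewise
affine, with slopes in $2\pi\Z$. One has $(z,y_0)\in\UH$ if and only if this
function is positive and affine near $y_0$ \cite{avila}.
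\item[(F4)] $L$ is continuous on $\R$ \cite{bj}.
\item[(F5)] If $L(E)=0$, the products of $n$ transfer matrices at energy $E$ have
norm $e^{o(n)}$, uniformly in $x\in\T$ \cite{furman}.
\end{enumerate}

\subsection{Green's functions}
Let $(z,y)\in\UH$ and $x\in\T_y$. The equation $H_xu=zu$ has solutions $u^\pm$
decaying at $\pm\infty$, which we normalize by $u^-_0u^+_1-u^-_1u^+_0=1$. The
operator $H_x-z$ is invertible, and its inverse has the matrix
\[
G_x(z;j,l)=u^-_{\min(j,l)}\,u^+_{\max(j,l)}.
\]
This is holomorphic in $(z,x)$ and is $O(e^{-c|j-l|})$, locally uniformly on
$\UH$. Put $g(z,x)=G_x(z;0,0)$. The next formula is classical (compare
\cite{jm,avila}).

\begin{Lemma}\label{deriv}
Let $(z,y)\in\UH$, and vary the potential on $\T_y$ in a $C^1$ family of complex
continuous functions, with derivative $w$. Then $L_y(z)$ has derivative
$\Re\int_{\T_y}w(x)g(z,x)\,dx$.
\end{Lemma}

\begin{proof}
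Take continuous sections $\mathbf u,\mathbf s$ of the unstable and stable bundles,
differentiable in the parameter, with $\det(\mathbf s,\mathbf u)=1$. Then
$S_z\mathbf u=\lambda\,\mathbf u(\cdot+\alpha)$,
$S_z\mathbf s=\lambda^{-1}\mathbf s(\cdot+\alpha)$ and $L_y(z)=\int\ln|\lambda|$.
Differentiate the first identity and apply $\det(S_z\mathbf s,\cdot)$. With
$b=\det(\mathbf s,\dot{\mathbf u})$ this gives
\[
\dot\lambda/\lambda=\det(S_z\mathbf s,\dot S_z\mathbf u)+b-b(\cdot+\alpha)
=wg+b-b(\cdot+\alpha).
\]
Now integrate.
\end{proof}

In particular,
\begin{equation}\label{slope}
\partial_yL_y(z)=\Re\int_{\T_y}iv'(x)g(z,x)\,dx\qquad\text{on }\UH.
\end{equation}
This slope is continuous and lies in $2\pi\Z$, so it is locally constant in $z$,
$y$ and the potential. Since $|g(z,x)|\le|\Im z|^{-1}$ for real $x$, letting
$|\Im z|\to\infty$ shows that
\begin{equation}\label{flat}
\partial_yL_y(z)=0\quad\text{for $y$ near $0$, whenever }z\notin\R.
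\end{equation}

The tridiagonal matrix $H_x-z$ also has two triangular inverses, for all $z$ and
$x$. For any two solutions $u^\pm$ with Wronskian $1$ as above, put
\[
T^+_x(z;j,l)=
\begin{cases}u^-_ju^+_l-u^+_ju^-_l,&l>j,\\0,&l\le j,\end{cases}
\qquad T^-_x(z;j,l)=T^+_x(z;l,j).
\]
For $l>j$, $T^+_x(z;j,l)$ is the value at $l$ of the solution equal to $0$ at $j$
and to $1$ at $j+1$. So it is an entry of a product of $l-j-1$ transfer matrices.
Comparing the two formulas, we find
\begin{equation}\label{rankone}
G_x(z;j,l)-T^+_x(z;j,l)=u^+_ju^-_l\qquad\text{for all }j,l.
\end{equation}

\subsection{Aubry duality}
Let $UV=e^{2\pi i\alpha}VU$. For real $\e,\delta$, let $\A_{\e,\delta}$ be the
Banach algebra of series
\[
X=\sum_{m,n\in\Z}X_{m,n}V^mU^n,\qquad
\|X\|=\sum_{m,n}|X_{m,n}|e^{-2\pi(\e m+\delta n)}<\infty.
\]
For $x\in\T_\e$ and $\theta\in\T_\delta$, the \emph{direct} and \emph{dual}
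matrices of $X$ are
\begin{equation}\label{reps}
X_x(j,l)=\sum_mX_{m,l-j}\,e^{2\pi im(x+j\alpha)},\qquad
\widehat X_\theta(j,l)=\sum_nX_{j-l,n}\,e^{2\pi in(\theta+l\alpha)}.
\end{equation}
In the first, $U$ is a shift and $V$ is diagonal. In the second the roles are
exchanged. Both maps are contractive representations of $\A_{\e,\delta}$. The first
acts on $\{u:(e^{2\pi\delta j}u_j)\in\ell^2\}$ and the second on
\[
\mathcal H_\e=\{u:(e^{-2\pi\e j}u_j)\in\ell^2\}.
\]
The matrices $X_x$, $x\in\T_\e$, determine $X$.

The element $H=U+U^{-1}+\sum_m\hat v_mV^m$ belongs to $\A_{\e,\delta}$ for
$|\e|<h$. Its direct matrix is \eqref{sch}. Its dual matrix is the Aubry dual
\[
(\widehat H_\theta u)_j=\sum_m\hat v_mu_{j-m}+2\cos2\pi(\theta+j\alpha)\,u_j,
\]
which is self-adjoint for real $\theta$. Taking Fourier coefficients in $x$, we
obtain two kinds of inverses of $H-z$ in these algebras. Being resolvents, they
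are holomorphic in $z$.

\begin{enumerate}
\item[(I1)] For $(z,y)\in\UH$, the Green's function on $\T_y$ defines $G^y(z)$.
Cauchy's estimate gives $|G^y_{m,n}(z)|\le Ce^{2\pi ym-c(|m|+|n|)}$, locally
uniformly in $z$. So $G^y(z)$ is the inverse of $H-z$ in $\A_{y,\delta}$ for all
small $|\delta|$. For $z\notin\R$ we write $R(z)=G^0(z)$. At real phases its two
matrices are resolvents of self-adjoint operators. Hence their norms, and all
$|R_{m,n}(z)|$, are at most $|\Im z|^{-1}$.
\item[(I2)] Let $L(E_0)=0$ and $\delta>0$. By (F5) there is $N$ such that products
of $N$ transfer matrices have norm less than $e^{\pi\delta N}$ at energy $E_0$ and
real phases. This persists for $z$ in a disc $D\ni E_0$ and $x$ in a thin strip.
So $|T^\pm_{m,n}(z)|\le Ce^{\pi\delta|n|-c|m|}$ on $D$, while $T^\pm_{m,n}=0$
unless $\pm n>0$. Thus $T^\pm(z)$ is the inverse of $H-z$ in $\A_{0,\pm\delta}$,
with norm bounded on $D$.
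\end{enumerate}

\subsection{Boundary values}

\begin{Lemma}\label{bv}
Let $F$ be holomorphic on $D\setminus\R$, with $|F(z)|\le M|\Im z|^{-2}$.
\begin{enumerate}
\item[(i)] The limits $F(E\pm i0)$ exist as distributions on $I$, and they commute
with multiplication by bounded holomorphic functions on $D$.
\item[(ii)] If $F(E+i0)=F(E-i0)$, then $F$ extends holomorphically to $D$.
\item[(iii)] If holomorphic functions $F_n$ obey the same bound and tend to $F$
pointwise, then $F_n(E\pm i0)\to F(E\pm i0)$ as distributions.
\end{enumerate}
\end{Lemma}

\begin{proof}
Parts (i) and (ii) are classical \cite[Section 3.1]{hor}. For (iii), let
$f\in C_c^\infty(I)$ and $\varphi(\eta)=\int f(E)F(E+i\eta)\,dE$. Then
$\varphi^{(p)}(\eta)=(-i)^p\int f^{(p)}(E)F(E+i\eta)\,dE$. For a fixed small
$\eta_0>0$, Taylor's formula gives
\[
\varphi(0+)=\sum_{p=0}^2\frac{(-\eta_0)^p}{p!}\varphi^{(p)}(\eta_0)
-\frac12\int_0^{\eta_0}\eta^2\varphi'''(\eta)\,d\eta .
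\]
Since $\eta^2|F_n|\le M$, dominated convergence applies to the right side. The
lower boundary value is treated in the same way.
\end{proof}

\section{Type I operators}\label{typeI}

\subsection{Type I energies}

\begin{Lemma}[\cite{gjy}]\label{open}
An energy $E$ is of Type I if and only if there is $\e\in(0,h)$ with
$(E,\e)\in\UH$ and $\partial_yL_y(E)|_{y=\e}=2\pi$. The set of Type I energies is
open.
\end{Lemma}

\begin{proof}
On $(0,h)$ the slopes of $L_y(E)/2\pi$ are nondecreasing nonnegative integers. So
$\bar\omega(E)=1$ exactly when the slope is $1$ on some subinterval. At an interior
point $\e$ of that subinterval we have $L_\e(E)>L(E)\ge0$, so $(E,\e)\in\UH$ by
(F3). Openness follows because $\UH$ is open and the slope is locally constant
there.
\end{proof}

\subsection{The rank one property of the dual}
For $X\in\A_{\e,\delta}$ with $|\e|<h$, put
\[
\nu(X)=\Re\sum_mm\,\hat v_{-m}X_{m,0}.
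\]
Formula \eqref{slope} says that $\nu(G^y(z))=\partial_yL_y(z)/2\pi$. By
\eqref{flat}, and since $T^\pm_{m,0}=0$,
\begin{equation}\label{nuzero}
\nu(R(z))=\nu(T^\pm(z))=0.
\end{equation}

\begin{Lemma}\label{rank}
Let $0<\e<h$ and $\delta\in\R$. Suppose that $H-z$ has inverses
$X\in\A_{0,\delta}$ and $Y\in\A_{\e,\delta}$. Then
\[
\rank(\widehat Y_\theta-\widehat X_\theta)\le\nu(Y)-\nu(X)
\qquad\text{for every }\theta\in\T_\delta .
\]
\end{Lemma}

\begin{proof}
Put $\mathcal B=\mathcal H_0+\mathcal H_\e$ and
$\mathcal N=\mathcal H_0\cap\mathcal H_\e$. These are the $\ell^2$ spaces with
weights $\min(1,e^{-2\pi\e j})$ and $\max(1,e^{-2\pi\e j})$. The matrix
$A=\widehat H_\theta-z$ is bounded on $\mathcal B$. It has the inverse
$\widehat X_\theta$ on $\mathcal H_0$ and the inverse $\widehat Y_\theta$ on
$\mathcal H_\e$. Hence $K=\widehat Y_\theta-\widehat X_\theta$ is a bounded map from
$\mathcal N$ into
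\[
\mathcal K=\{u\in\mathcal B:Au=0\}.
\]
It suffices to compute $\dim\mathcal K$.

Let $P$ be multiplication by the indicator $(P_j)$ of $\{j\ge0\}$, and let
$\Gamma=AP-PA$. Then $\Gamma(l,j)=\hat v_{l-j}(P_j-P_l)$, which vanishes unless
$|l-j|=|l|+|j|$. So these entries are $O(e^{-2\pi\e'(|l|+|j|)})$ for some
$\e'>\e$, and $\Gamma:\mathcal B\to\mathcal N$ is of trace class.

Let $u\in\mathcal K$. Then $Pu\in\mathcal H_\e$, $(1-P)u\in\mathcal H_0$, and
$\Gamma u=APu=-A(1-P)u$. Therefore
\[
K\Gamma u=\widehat Y_\theta APu+\widehat X_\theta A(1-P)u=u .
\]
Thus $K\Gamma$ is a trace class projection of $\mathcal B$ onto $\mathcal K$, and
\[
\dim\mathcal K=\tr K\Gamma=\sum_{j,l}K(j,l)\,\hat v_{l-j}\,(P_j-P_l).
\]
Since $|K(j,l)|\le Ce^{2\pi\e|j-l|}$, the series converges uniformly in $\theta$.
Its sum is thus a continuous integer valued function on $\T_\delta$, and equals
its mean. By \eqref{reps}, the mean of $K(j,l)$ is $Y_{j-l,0}-X_{j-l,0}$. Finally
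$\sum_{j-l=m}(P_j-P_l)=m$, so $\dim\mathcal K=\nu(Y)-\nu(X)$.
\end{proof}

\section{Puig's argument by averaging}\label{spuig}

Fix a disc $D$ and $\rho>0$, and let
\[
\Omega=\big((D\setminus\R)\times\T\big)\cup(D\times\T_\rho)\cup(D\times\T_{-\rho}).
\]
Consider continuous functions $F(z,\phi)$ on $\Omega$, holomorphic in $z$, with
$|F|\le M(|\Im z|+|\Im\phi|)^{-2}$. Let $F_0(z)$ and $F_\pm(z)$ be the means of $F$
over $\T$ and $\T_{\pm\rho}$, and define a distribution on $I$ by
\[
\Delta F=F_0(E+i0)+F_0(E-i0)-F_+(E)-F_-(E).
\]
By Lemma~\ref{bv}(iii), $\Delta$ is continuous under pointwise convergence with a
common constant $M$. A \emph{multiplier} is a bounded holomorphic function on
$D\times\{\phi\in\C/\Z:|\Im\phi|<\rho'\}$, for some $\rho'>\rho$. By Cauchy's
theorem, $\Delta w=0$ for every multiplier $w$.

\begin{Proposition}\label{puig}
Let $\G(z,\phi)$, $(z,\phi)\in\Omega$, be operators on $\ell^2(\Z)$ with
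$\|\G\|\le M(|\Im z|+|\Im\phi|)^{-1}$. Suppose that their entries are continuous
and holomorphic in $z$, and that $\G(z,\phi;n,n)=\gamma(z,\phi+n\alpha)$ for some
function $\gamma$. Assume that
\begin{enumerate}
\item[(a)] $\Delta\big(e^{2\pi im\phi}\G(j,l)\big)=0$ for all $m,j,l\in\Z$;
\item[(b)] $\rank(\G-Y)\le1$ on $\Omega$, for some matrix $Y$ whose entries are
multipliers.
\end{enumerate}
Then $\gamma_0\equiv\gamma_+$ on $D^+$, or $\gamma_0\equiv\gamma_-$ on $D^+$.
\end{Proposition}

\begin{proof}
A multiplier has a Fourier series $w=\sum_mw_m(z)e^{2\pi im\phi}$ that converges
uniformly on $\Omega$. So (a) and Lemma~\ref{bv} give $\Delta(w\,\G(j,l))=0$ for
every multiplier $w$. Let
\[
Q_n=\G(0,0)\G(n,n)-\G(0,n)\G(n,0),\qquad n\ge1.
\]
By (b), the minor of $\G-Y$ with rows and columns $\{0,n\}$ vanishes. That is,
\begin{align*}
Q_n={}&Y(n,n)\G(0,0)+Y(0,0)\G(n,n)-Y(n,0)\G(0,n)-Y(0,n)\G(n,0)\\
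&-Y(0,0)Y(n,n)+Y(0,n)Y(n,0).
\end{align*}
Hence $\Delta Q_n=0$ for each $n$. Note that no bound on $Y$ uniform in $n$ is
needed.

On the other hand, $|Q_n|\le2M^2(|\Im z|+|\Im\phi|)^{-2}$ for all $n$. At each
point of $\Omega$ we have $\G(0,n)\G(n,0)\to0$, because $\G$ is a bounded operator.
The orbit $\phi+n\alpha$ is equidistributed on its circle. So
$\frac1N\sum_{n=1}^NQ_n$ tends pointwise to $\gamma(z,\phi)$ times the mean of
$\gamma(z,\cdot)$ over that circle. The three means of this limit are
$\gamma_0^2$ and $\gamma_\pm^2$, and $\Delta$ annihilates it. Together with
$\Delta\gamma=0$, this gives
\begin{align}
\gamma_0(E+i0)+\gamma_0(E-i0)&=\gamma_+(E)+\gamma_-(E),\label{sum}\\
(\gamma_0^2)(E+i0)+(\gamma_0^2)(E-i0)&=\gamma_+(E)^2+\gamma_-(E)^2.\label{squares}
\end{align}
By \eqref{sum} and Lemma~\ref{bv}(ii), there is a holomorphic function $a$ on $D$
equal to $\gamma_0$ on $D^+$ and to $\gamma_++\gamma_--\gamma_0$ on $D^-$. Now
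\eqref{squares} reads
\[
0=a^2+(\gamma_++\gamma_--a)^2-\gamma_+^2-\gamma_-^2=2(a-\gamma_+)(a-\gamma_-)
\qquad\text{on }I.
\]
So one of the two holomorphic factors vanishes identically on $D$.
\end{proof}

\section{Kotani theory by a first variation}\label{skotani}

We treat two situations together.
\begin{enumerate}
\item[(A)] For some $\e\in(0,h)$ and $k\ge1$, we have
$\overline D\times\{\pm\e\}\subset\UH$ with slopes $\pm2\pi k$, and
$L(E)=L_\e(E)-2\pi k\e$ on $I$. Here we put $X^\pm=G^{\pm\e}$.
\item[(B)] $L=0$ on $I$, and $D$ is as in (I2) for some $\delta>0$. Here we put
$X^\pm=T^\pm$.
\end{enumerate}

\begin{Proposition}\label{kotani}
In both situations, for all $m,n\in\Z$, the distribution
\[
\Lambda_{m,n}=R_{m,n}(E+i0)+R_{m,n}(E-i0)-X^+_{m,n}(E)-X^-_{m,n}(E)
\]
vanishes on $I$.
\end{Proposition}

\begin{proof}
\textbf{Step 1: $n=0$.} Let $w$ be a real trigonometric polynomial. A superscript
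$(t)$ refers to the potential $v+tw$, with $t$ real and small. Put
\[
\underline L^{(t)}=L^{(t)}_\e-2\pi k\e\quad\text{in (A)},\qquad
\underline L^{(t)}=0\quad\text{in (B)}.
\]
Then
\begin{equation}\label{touch}
L^{(t)}\ge\underline L^{(t)}\quad\text{on $I$, with equality for }t=0.
\end{equation}
Indeed, in (A) the slope at $y=\e$ is still $2\pi k$ for small $t$, and a convex
function lies above its tangents. Moreover, uniformly on $I$,
\begin{equation}\label{lower}
\lim_{t\to0}\frac2t\big(\underline L^{(t)}-\underline L^{(0)}\big)
=\sum_m\hat w_{-m}\big(X^+_{m,0}+X^-_{m,0}\big).
\end{equation}
In (A) this follows from Lemma~\ref{deriv} and
$g(E,\bar x)=\overline{g(E,x)}$. In (B) both sides are zero.

For $z\notin\R$ and $t>0$ let
\[
F_t(z)=\frac1t\int_0^t\!\!\int_\T w(x)g^{(s)}(z,x)\,dx\,ds .
\]
These functions are holomorphic and bounded by $\|w\|_\infty|\Im z|^{-1}$. As
$t\downarrow0$ they tend pointwise to $F=\sum_m\hat w_{-m}R_{m,0}$. By
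Lemma~\ref{deriv},
\[
F_t(z)+F_t(\bar z)=2\Re F_t(z)=\frac2t\big(L^{(t)}(z)-L(z)\big).
\]
Let $\Im z\downarrow0$. By (F1) and \eqref{touch}, as distributions on $I$,
\[
F_t(E+i0)+F_t(E-i0)=\frac2t\big(L^{(t)}-L\big)
\ge\frac2t\big(\underline L^{(t)}-\underline L^{(0)}\big).
\]
Now let $t\downarrow0$. Lemma~\ref{bv}(iii) and \eqref{lower} give
$\sum_m\hat w_{-m}\Lambda_{m,0}\ge0$. Replacing $w$ by $-w$ gives equality. Since
$w$ was arbitrary, $\Lambda_{m,0}=0$ for all $m$.

\textbf{Step 2: all $n$.} Each of $R$, $X^+$, $X^-$ solves $(H-z)X=1$. Take the
coefficient of $V^mU^n$ and form the combination that defines $\Lambda$. The
constant terms cancel, and we get
\begin{equation}\label{rec}
e^{2\pi im\alpha}\Lambda_{m,n-1}+e^{-2\pi im\alpha}\Lambda_{m,n+1}
=E\Lambda_{m,n}-\sum_p\hat v_p\Lambda_{m-p,n}.
\end{equation}
The sum over $p$ commutes with boundary values by Lemma~\ref{bv}(iii), because
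$|R_{m-p,n}|\le|\Im z|^{-1}$. For $X^\pm$ it converges uniformly, by (I1) and (I2).

The direct matrices of $R$, $G^{\pm\e}$ and $T^++T^-$ are symmetric. By
\eqref{reps}, the identity $X_x(0,1)=X_x(1,0)$ means
$X_{m,1}=e^{2\pi im\alpha}X_{m,-1}$. So
$\Lambda_{m,1}=e^{2\pi im\alpha}\Lambda_{m,-1}$. By Step 1, equation \eqref{rec}
with $n=0$ becomes
\[
(1+e^{-2\pi im\alpha})\Lambda_{m,1}=0 .
\]
As $\alpha$ is irrational, $\Lambda_{m,\pm1}=0$ for all $m$. Induction on $|n|$ in
\eqref{rec} finishes the proof.
\end{proof}

\section{The supercritical case. Proof of Theorem \ref{main3}}\label{super}

Suppose that $L>0$ at an interior point of $\Sigma$. By (F4), $L>0$ on an open
interval $J\subset\Sigma$. By (F2), (F3) and evenness, $\omega\ge1$ on $J$. Choose
$E_0\in J$ at which the integer $\omega$ takes its least value $k$ on $J$. Choose
$\e>0$ with $2\e<h$ such that $y\mapsto L_y(E_0)$ is affine on $[0,2\e]$.

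By (F3), $(E_0,\pm\e)\in\UH$, with slopes $\pm2\pi k$. The same holds on the
closure of a small disc $D$ centered at $E_0$, with $I\subset J$. For $E\in I$, the
convex function $y\mapsto L_y(E)$ has right slope at least $2\pi k$ at $0$ and slope
$2\pi k$ at $\e$. So it is affine on $[0,\e]$, and we are in situation (A).

Apply Proposition~\ref{puig} with
\[
\rho=\e,\qquad\phi=x,\qquad\G=(H_x-z)^{-1},\qquad Y=T^+_x(z).
\]
On the three parts of $\Omega$, $\G$ is the direct matrix of $R$, $G^\e$ and
$G^{-\e}$. The norm bound follows from (I1), and $\gamma=g$. By \eqref{reps},
$\Delta(e^{-2\pi imx}\G(j,l))=e^{2\pi imj\alpha}\Lambda_{m,l-j}$, so
Proposition~\ref{kotani} gives (a). The entries of $Y$ are polynomials in $z$ and in
translates of $v$, so they are multipliers, and \eqref{rankone} gives (b).

We conclude that for $y=\e$ or for $y=-\e$,
\[
\int_\T g(z,x)\,dx=\int_{\T_y}g(z,x)\,dx\qquad\text{for all }z\in D^+.
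\]
By Lemma~\ref{deriv} with constant $w$, the functions $L$ and $L_y$ then have the
same gradient on $D^+$. So $L_y-L$ is constant there. Letting
$z=E_0+i\eta\to E_0$ and using (F1), we see that the constant is $2\pi k\e$.

However, for $z\in D^+$ the convex function $s\mapsto L_s(z)$ has slopes in
$[-2\pi k,2\pi k]$ on $[-\e,\e]$, and it is constant near $0$ by \eqref{flat}. Hence
$L_y(z)-L(z)<2\pi k\e$, a contradiction. \qed

\section{The (sub)critical case. Proof of Theorems \ref{main1} and \ref{main2}}
\label{sub}

\begin{Theorem}\label{zero}
If $L=0$ on an open interval, then no energy in that interval is of Type I.
\end{Theorem}

\begin{proof}
Suppose that $E_0$ in the interval is of Type I, and take $\e$ from
Lemma~\ref{open}. By (I1), there are $\delta>0$ and a disc $D$ centered at $E_0$ on
which $\nu(G^\e(z))=1$ and $G^\e(z)$ is bounded in both $\A_{\e,2\delta}$ and
$\A_{\e,-2\delta}$. Shrink $D$ so that $L=0$ on $I$ and (I2) holds with this
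$\delta$. We are then in situation (B).

Apply Proposition~\ref{puig} with
\[
\rho=\delta,\qquad\phi=\theta,\qquad\G=(\widehat H_\theta-z)^{-1},\qquad
Y=\widehat{G^\e(z)}_\theta .
\]
On the three parts of $\Omega$, $\G$ is the dual matrix of $R$, $T^+$ and $T^-$. It
acts on $\mathcal H_0=\ell^2(\Z)$, with the required norm bound by (I1) and (I2).
By \eqref{reps}, its diagonal has the required form, and
$\Delta(e^{-2\pi in\theta}\G(j,l))=e^{2\pi inl\alpha}\Lambda_{j-l,n}$. So
Proposition~\ref{kotani} gives (a). Each entry of $Y$ is bounded and holomorphic on
$D\times\{|\Im\theta|<2\delta\}$, so it is a multiplier. Finally, apply
Lemma~\ref{rank} on each of the circles $\T$ and $\T_{\pm\delta}$. By
\eqref{nuzero} it gives $\rank(\G-Y)\le1$, which is (b).

Here $\gamma_0=R_{0,0}$ and $\gamma_\pm=T^\pm_{0,0}=0$. Proposition~\ref{puig}
therefore says that $R_{0,0}(z)=\int_\T g(z,x)\,dx$ vanishes on $D^+$. This is
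impossible, since $\Im g(z,x)>0$ for $\Im z>0$ and real $x$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
By Theorems \ref{main3} and \ref{zero}, no interior point of $\Sigma$ is of Type I.
An open interval contained in $\overline{\Sigma^1}$ would lie in $\Sigma$ and meet
$\Sigma^1$. So the compact set $\overline{\Sigma^1}$ contains no interval. By
Lemma~\ref{open}, $\Sigma^1$ is relatively open in $\Sigma$, which has no isolated
points by (F1). Hence $\overline{\Sigma^1}$ has no isolated points either. This
proves Theorem~\ref{main2}. For a Type I operator $\Sigma^1=\Sigma\ne\emptyset$, and
Theorem~\ref{main1} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{avila2} A. Avila. Density of positive Lyapunov exponents for
$SL(2,\R)$-cocycles. {\it J. Amer. Math. Soc.} {\bf 24} (2011), 999--1014.

\bibitem{avila} A. Avila. Global theory of one-frequency Schr\"odinger operators.
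{\it Acta Math.} {\bf 215} (2015), 1--54.

\bibitem{aj} A. Avila and S. Jitomirskaya. The Ten Martini Problem.
{\it Ann. of Math.} {\bf 170} (2009), 303--342.

\bibitem{as} J. Avron and B. Simon. Almost periodic Schr\"odinger operators II. The
integrated density of states. {\it Duke Math. J.} {\bf 50} (1983), 369--391.

\bibitem{bj} J. Bourgain and S. Jitomirskaya. Continuity of the Lyapunov exponent
for quasiperiodic operators with analytic potential. {\it J. Stat. Phys.}
{\bf 108} (2002), 1203--1218.

\bibitem{cey} M. Choi, G. Elliott and N. Yui. Gauss polynomials and the rotation
algebra. {\it Invent. Math.} {\bf 99} (1990), 225--246.

\bibitem{cs} W. Craig and B. Simon. Subharmonicity of the Lyaponov index.
{\it Duke Math. J.} {\bf 50} (1983), 551--560.

\bibitem{df} D. Damanik and J. Fillman. {\it One-Dimensional Ergodic Schr\"odinger
Operators I. General Theory.} Grad. Stud. Math. 221, Amer. Math. Soc., 2022.

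\bibitem{furman} A. Furman. On the multiplicative ergodic theorem for uniquely
ergodic systems. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 33} (1997),
797--815.

\bibitem{ge} L. Ge. The Dry Ten Martini Problem for subcritical Type I operators.
arXiv:2609.37438.

\bibitem{gj} L. Ge and S. Jitomirskaya. Intrinsic symplectic structure and sharp
arithmetic universality. arXiv:2407.08866.

\bibitem{gjy0} L. Ge, S. Jitomirskaya and J. You. Kotani theory, Puig's argument,
and stability of the Ten Martini Problem. arXiv:2308.09321.

\bibitem{gjy} L. Ge, S. Jitomirskaya and J. You. The Robust Ten Martini Problem.
arXiv:2609.15812.

\bibitem{gjy2} L. Ge, S. Jitomirskaya and J. You. The Supercritical Ten Martini
Problem. arXiv:2611.13068.

\bibitem{gjyz} L. Ge, S. Jitomirskaya, J. You and Q. Zhou. Multiplicative Jensen's
formula and quantitative global theory of one-frequency Schr\"odinger operators.
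{\it Forum Math. Pi} {\bf 14} (2026), e1.

\bibitem{gs} M. Goldstein and W. Schlag. On resonances and the formation of gaps in
the spectrum of quasi-periodic Schr\"odinger equations. {\it Ann. of Math.}
{\bf 173} (2011), 337--475.

\bibitem{hsy} R. Han, W. Schlag and F. Yang. Cantor spectrum at a fixed Diophantine
frequency. arXiv:2611.31904.

\bibitem{hof} D. R. Hofstadter. Energy levels and wave functions of Bloch electrons
in rational and irrational magnetic fields. {\it Phys. Rev. B} {\bf 14} (1976),
2239--2249.

\bibitem{hor} L. H\"ormander. {\it The Analysis of Linear Partial Differential
Operators I.} 2nd ed., Springer, 1990.

\bibitem{johnson} R. Johnson. Exponential dichotomy, rotation number, and linear
differential operators with bounded coefficients. {\it J. Differential Equations}
{\bf 61} (1986), 54--78.

\bibitem{jm} R. Johnson and J. Moser. The rotation number for almost periodic
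potentials. {\it Comm. Math. Phys.} {\bf 84} (1982), 403--438.

\bibitem{kot} S. Kotani. Ljapunov indices determine absolutely continuous spectra of
stationary random one-dimensional Schr\"odinger operators. In {\it Stochastic
Analysis (Katata/Kyoto, 1982)}, North-Holland, 1984, 225--247.

\bibitem{lwyz} X. Li, Z. Wang, J. You and Q. Zhou. Transfer operators, canonical
center dynamics, and spectral applications for long-range operators.
arXiv:2606.29154.

\bibitem{lxz} X. Li, D. Xu and Q. Zhou. Monotonicity, global symplectification and
the stability of Dry Ten Martini Problem. arXiv:2601.02222.

\bibitem{puig} J. Puig. Cantor spectrum for the almost Mathieu operator.
{\it Comm. Math. Phys.} {\bf 244} (2004), 297--309.

\bibitem{riedel} N. Riedel. Persistence of gaps in the spectrum of certain almost
periodic operators. {\it Adv. Theor. Math. Phys.} {\bf 16} (2012), 693--712.

\bibitem{sim} B. Simon. Kotani theory for one-dimensional stochastic Jacobi
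matrices. {\it Comm. Math. Phys.} {\bf 89} (1983), 227--234.

\end{thebibliography}
\end{document}
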